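\documentclass[oneside,notitlepage,12pt]{article}

\usepackage{amssymb}
\usepackage[leqno]{amsmath}
\usepackage{amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\phi}{\varphi}
\newcommand{\subs}{\subseteq}
\newcommand{\tup}[1]{\langle #1\rangle}

\title{Complete uniquely complemented lattices: an approach through embedding-projection pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Using uncountable sequences of embedding-projection pairs, we show that every lattice embeds into a complete uniquely complemented lattice. In particular, such lattices need not be distributive, which settles a problem left open by Dilworth's theorem of 1945. By way of contrast, we describe an orthomodular lattice that embeds into no complete orthomodular lattice.
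\end{abstract}

\tableofcontents

\section{Introduction}

A common way of building a structure with prescribed properties is to meet the requirements step by step and to take the union of the resulting chain. Completeness does not fit well into this scheme. The union has subsets that were not present at any step, and supplying their suprema afterwards may ruin what has been achieved. One of the oldest instances of this difficulty concerns lattices with unique complements.

A bounded lattice is \emph{uniquely complemented} if for each element $x$ there is exactly one $y$ with $x\wedge y=0$ and $x\vee y=1$. Boolean algebras have this property, and the question whether there are other examples is traditionally traced back to Huntington~\cite{Hun}. The early evidence suggested that there are none. For instance, Birkhoff \& Ward~\cite{BW} showed that a complete atomic uniquely complemented lattice is a power set. In 1945, however, Dilworth~\cite{Dil} proved that \emph{every} lattice is a sublattice of a uniquely complemented one. Simpler proofs and stronger versions were found by Chen \& Gr\"atzer~\cite{CG} and by Adams \& Sichler~\cite{AS}.

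These constructions do not provide complete lattices, and so the following problem remained:
\begin{quote}
\emph{Is every complete uniquely complemented lattice distributive?}
\end{quote}
It is discussed in Sali\u\i's monograph~\cite{Sal} and in Gr\"atzer's survey~\cite{Gra}. The answer is affirmative for algebraic lattices (Sali\u\i, see~\cite{Sal}) and, more generally, for weakly atomic ones (Bandelt \& Padmanabhan~\cite{BP}). One cannot simply complete an arbitrary example, since the MacNeille completion may destroy unique complementation (Harding~\cite{Har94}). The closest result known to us is also due to Harding~\cite{Har08}: given an infinite cardinal $\kappa$, every complete lattice in which each element has at most one complement embeds, with all joins and meets preserved, into a \emph{$\kappa$-complete} uniquely complemented lattice. The larger lattice depends on $\kappa$, so this does not decide the problem. We remove the cardinal from the statement.

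\begin{thmA}
A complete lattice is a complete sublattice of a complete uniquely complemented lattice if and only if each of its elements has at most one complement. Consequently, every lattice embeds into a complete uniquely complemented lattice.
\end{thmA}

The proof needs no set-theoretic assumptions beyond ZFC. It gives a non-distributive example of cardinality $2^{\aleph_0}$, which is the least possible. It also shows that every uniquely complemented lattice embeds into a complete one, with complements preserved.

The method comes from Kubi\'s's theory of Fra\"iss\'e sequences~\cite{Kub}, where a large object is handled through a long sequence in a suitable category of small ones. In~\cite[Sections 6 and 7]{Kub} the arrows are embedding-projection pairs and the sequences are \emph{semi-continuous}, that is, continuous in just one of the two components. We apply this to complete lattices, asking for continuity of the projections. It turns out that under a mild chain condition the union of such a sequence is already complete, so no final completion is needed. Moreover, the arrows can be restricted in such a way that limit steps create no complements. We do not aim at homogeneity, hence amalgamations play no role and our arguments are self-contained.

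Some other ingredients have predecessors too. Inverse limits along projections go back to Scott~\cite{Sco}. Our completeness argument is related to the preservation of chain conditions in iterated forcing~\cite{ST} and to \v S\v cepin's analysis of uncountable inverse sequences~\cite{Shch}. Adding complements along a chain, while controlling each new element by its best lower and upper approximations in the old lattice, is the classical strategy in this subject, see~\cite{CG, AS, Har08}.

There is a second well-known completion problem for complemented lattices: does every orthomodular lattice embed into a complete orthomodular lattice? See~\cite{Kal, BH, HarS} for its history. It is known that neither the MacNeille completion nor the canonical one will do~\cite{Har91, Har98}, and it follows from a theorem of Kaplansky~\cite{Kap} that some modular ortholattices have no complete \emph{modular} extension, see~\cite{HarS}. To our knowledge, the general question has been open. The orthomodular law itself provides embedding-projection pairs, and this time they yield an obstruction.

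\begin{thmB}
There is a modular ortholattice with four generators that cannot be embedded into any $\sigma$-complete orthomodular lattice.
\end{thmB}

Section~\ref{SecPrelim} fixes the terminology. In Section~\ref{SecSeq} we describe limits of sequences of complete lattices and prove the completeness theorem. Section~\ref{SecCompl} introduces the appropriate arrows and contains the main construction, whose consequences, including Theorem~A, are collected in Section~\ref{SecApp}. Theorem~B is proved in Section~\ref{SecOML}, which can be read independently.

\section{Preliminaries}\label{SecPrelim}

Bounded lattices are assumed to satisfy $0\ne1$. An element is \emph{proper} if it differs from $0$ and $1$. We call $\{x,y\}$ a \emph{complementary pair} if $x\wedge y=0$ and $x\vee y=1$. Apart from $\{0,1\}$, such a pair consists of proper elements. A bounded lattice \emph{has no comparable complements} if $x=y$ whenever $x\le y$ are complements of the same element. This certainly holds if each element has at most one complement. Standard facts on lattices can be found in~\cite{LTF}.

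Throughout, $\kappa$ denotes an uncountable regular cardinal, and ``increasing'' is meant in the non-strict sense. A poset will be called \emph{$\kappa$-Noetherian} if every increasing sequence of length $\kappa$ in it is eventually constant. This property is preserved by passing to subposets, by adjoining bounds and, as $\kappa$ is regular, by products of fewer than $\kappa$ factors. The power set of a set of cardinality $<\kappa$ is $\kappa$-Noetherian. So is the family of all finite subsets of an arbitrary set, ordered either by inclusion or by reversed inclusion.

\subsection{Embedding-projection pairs}

A subset $K$ of a complete lattice $L$ is a \emph{complete sublattice} if it is closed under all joins and meets, including the empty ones. In that case, for every $x\in L$ there is a least element $r(x)$ of $K$ above $x$. We call $r\colon L\to K$ the \emph{projection}. It is characterized by
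$$r(x)\le c\iff x\le c\qquad(x\in L,\ c\in K).$$
It follows that $r$ preserves all joins and is the identity on $K$. Thus the inclusion and $r$ form an embedding-projection pair, in the sense of~\cite[Section 6]{Kub}, over the category of complete lattices and join-preserving maps. Since $x\le r(x)$, we have $r(x)=0$ only for $x=0$. Clearly, a composition of projections is a projection.

By a \emph{sequence of complete lattices} we mean a family $\{L_\alpha\}_{\alpha<\delta}$, indexed by an ordinal, such that $L_\alpha$ is a complete sublattice of $L_\beta$ whenever $\alpha\le\beta<\delta$. The projections onto $L_\alpha$ combine to a single map
$$r_\alpha\colon\bigcup_{\beta<\delta}L_\beta\to L_\alpha,$$
and $r_\alpha\circ r_\beta=r_\alpha$ for $\alpha\le\beta$. Note that a join or a meet computed in $L_\alpha$ remains such in the union, because each upper or lower bound belongs to some $L_\beta$.

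\section{Sequences of complete lattices}\label{SecSeq}

This section explains how to obtain a complete lattice as the union of a sequence. Complements are not involved yet.

\subsection{Limits}

Fix a sequence $\{L_\alpha\}_{\alpha<\delta}$ of complete lattices, where $\delta$ is a limit ordinal. A \emph{thread} is an element $x=\tup{x_\alpha}_{\alpha<\delta}$ of $\prod_{\alpha<\delta}L_\alpha$ such that $r_\alpha(x_\beta)=x_\alpha$ for $\alpha\le\beta<\delta$. In particular, $x_\beta\le x_\alpha$ for $\alpha\le\beta$. The set of all threads, ordered coordinate-wise, will be called the \emph{limit} of the sequence. Each $c\in\bigcup_{\alpha<\delta}L_\alpha$ determines the thread $\hat c=\tup{r_\alpha(c)}_{\alpha<\delta}$.

\begin{lemma}\label{LmLimit}
The limit $L_\delta$ is a complete lattice, and the map $c\mapsto\hat c$ identifies each $L_\beta$, $\beta<\delta$, with a complete sublattice of $L_\delta$. After this identification, every $x\in L_\delta$ satisfies
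$$r_\beta(x)=x_\beta\quad\text{for }\beta<\delta,\qquad\text{and}\qquad x=\bigwedge_{\beta<\delta}x_\beta.$$
\end{lemma}

\begin{proof}
Projections preserve joins, so the coordinate-wise join of any set of threads is a thread. Hence $L_\delta$ is complete.

Fix $\beta<\delta$. The map $c\mapsto\hat c$ is one-to-one on $L_\beta$, because $r_\beta(c)=c$. It preserves the joins of $L_\beta$, because the restriction of $r_\alpha$ to $L_\beta$ is a projection for $\alpha<\beta$ and an inclusion for $\alpha\ge\beta$. Next, for a thread $x$ and for $c\in L_\beta$ we have
\begin{equation}\label{EqAdj}
x\le\hat c\iff x_\beta\le c.
\end{equation}
Indeed, if $x_\beta\le c$ then $x_\alpha=r_\alpha(x_\beta)\le r_\alpha(c)$ for $\alpha\le\beta$, and $x_\alpha\le x_\beta\le c=r_\alpha(c)$ for $\alpha\ge\beta$. The converse is trivial.

Given $C\subs L_\beta$ with meet $m$, it follows from (\ref{EqAdj}) that a thread is below $\hat c$ for all $c\in C$ if and only if it is below $\hat m$. Thus meets are preserved as well, and (\ref{EqAdj}) says that $x\mapsto x_\beta$ is the projection. Finally, again by (\ref{EqAdj}), a thread $y$ is a lower bound of $\{x_\beta\colon\beta<\delta\}$ exactly when $y_\beta\le x_\beta$ for all $\beta$, that is, when $y\le x$.
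\end{proof}

\subsection{Semi-continuity and completeness}

A sequence $\{L_\alpha\}_{\alpha<\kappa}$ of complete lattices is \emph{semi-continuous} if $L_\delta$ is the limit of $\{L_\alpha\}_{\alpha<\delta}$, with the identification above, for every limit ordinal $\delta<\kappa$. This is the notion from~\cite{Kub}, taken with respect to projections.

\begin{theorem}[Completeness]\label{ThmComplete}
Let $\{L_\alpha\}_{\alpha<\kappa}$ be a semi-continuous sequence of $\kappa$-Noetherian complete lattices. Then $L=\bigcup_{\alpha<\kappa}L_\alpha$ is a $\kappa$-Noetherian complete lattice, and each $L_\alpha$ is a complete sublattice of $L$.
\end{theorem}

\begin{proof}
Fix an increasing sequence $\{z_\xi\}_{\xi<\kappa}$ in $L$. For each $\alpha<\kappa$, the sequence $\{r_\alpha(z_\xi)\}_{\xi<\kappa}$ is increasing in $L_\alpha$, hence eventually constant. We can therefore choose $f(\alpha)<\kappa$ so that $z_\alpha\in L_{f(\alpha)}$ and
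$$r_\alpha(z_\xi)\le r_\alpha(z_{f(\alpha)})\qquad\text{for every }\xi<\kappa.$$
As $\kappa$ is regular and uncountable, there is a limit ordinal $\delta<\kappa$ such that $f(\alpha)<\delta$ for all $\alpha<\delta$. The set $\{z_\alpha\colon\alpha<\delta\}$ is contained in $L_\delta$; let $y\in L_\delta$ be its join. Given $\alpha<\delta$ and $\xi<\kappa$, we have
$$z_\xi\le r_\alpha(z_\xi)\le r_\alpha(z_{f(\alpha)})\le r_\alpha(y).$$
By Lemma~\ref{LmLimit}, $y=\bigwedge_{\alpha<\delta}r_\alpha(y)$ holds in $L_\delta$, and hence also in $L$. Thus $z_\xi\le y$ for every $\xi<\kappa$. On the other hand, $y$ is the join of $\{z_\alpha\colon\alpha<\delta\}$ in $L$ as well, so $y\le z_\delta$. It follows that $z_\xi=y$ for all $\xi\ge\delta$. This shows that $L$ is $\kappa$-Noetherian.

Now fix $X\subs L$. Every subset of $X$ of cardinality $<\kappa$ lies in some $L_\alpha$ and therefore has a join in $L$. Suppose that none of these joins is an upper bound of $X$. Then we can choose inductively $x_\xi\in X$, $\xi<\kappa$, with $x_\xi\not\le\bigvee_{\eta<\xi}x_\eta$. The elements $\bigvee_{\eta<\xi}x_\eta$ form a strictly increasing sequence of length $\kappa$, a contradiction. So one of the joins in question is an upper bound of $X$, and then it is the least one. Hence $L$ is complete. We have already noted that the joins and meets of $L_\alpha$ are preserved in $L$.
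\end{proof}

The following example shows that semi-continuity cannot be omitted.

\begin{example}
Let $L$ be the linearly ordered set consisting of a strictly increasing sequence $\{a_\xi\}_{\xi<\omega_1}$ followed by a strictly decreasing sequence $\{b_\xi\}_{\xi<\omega_1}$. The sets $L_\alpha=\{a_\xi,b_\xi\colon\xi\le\alpha\}$ form a sequence of countable complete lattices. Their union $L$ is not complete.
\end{example}

\section{Complements}\label{SecCompl}

In order to use Theorem~\ref{ThmComplete}, we need to control complementary pairs at limit steps and to add complements at successor steps.

\subsection{Admissible extensions}

Let $K$ be a complete sublattice of $L$, with projection $r$. We say that the extension $K\subs L$ is \emph{admissible} if the following holds:
\begin{enumerate}
\item[(M)] $r(x\wedge y)=r(x)\wedge r(y)$ whenever $x,y\in L$ and $x\wedge y\ne0$.
\end{enumerate}
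Since projections send nonzero elements to nonzero ones, a composition of admissible extensions is admissible. These extensions are the arrows of the category in which our sequence will live.

\begin{lemma}\label{LmNoNew}
Let $\delta$ be a limit ordinal and let $\{L_\alpha\}_{\alpha<\delta}$ be a sequence of complete lattices with limit $L_\delta$. Assume that $L_\alpha\subs L_\beta$ is admissible for all $\alpha\le\beta<\delta$.
\begin{enumerate}
\item[(a)] The extension $L_\alpha\subs L_\delta$ is admissible for every $\alpha<\delta$.
\item[(b)] If each $L_\alpha$, $\alpha<\delta$, has no comparable complements, then every complementary pair of $L_\delta$ is contained in some $L_\alpha$ with $\alpha<\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix threads $x,y$. There are two possibilities. If $x_\alpha\wedge y_\alpha=0$ for some $\alpha<\delta$ then $x\wedge y=0$, because $x\le x_\alpha$ and $y\le y_\alpha$. Otherwise, by (M), $\tup{x_\alpha\wedge y_\alpha}_{\alpha<\delta}$ is a nonzero thread, and it is obviously the meet of $x$ and $y$. Since $r_\alpha$ is the $\alpha$th coordinate map, this proves (a).

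Now assume that $\{x,y\}$ is a complementary pair. By the above, $x_\alpha\wedge y_\alpha=0$ for some $\alpha<\delta$. For $\alpha\le\beta<\delta$ we get
$$x_\beta\wedge y_\alpha\le x_\alpha\wedge y_\alpha=0\qquad\text{and}\qquad x_\beta\vee y_\alpha\ge x\vee y=1.$$
Thus $x_\beta\le x_\alpha$ are both complements of $y_\alpha$ in $L_\beta$, and so $x_\beta=x_\alpha$. By Lemma~\ref{LmLimit}, $x=x_\alpha\in L_\alpha$. Symmetrically, $y\in L_\alpha$.
\end{proof}

\subsection{Adding complements}

Fix a complete lattice $K$ and a set $A$ of proper elements of $K$. We shall define an extension $K[A]$ containing a new complement $u_a$ of each $a\in A$.

Let $W$ be the set of all quadruples $x=\tup{p_x,q_x,S_x,T_x}$, where $p_x\le q_x$ are elements of $K$ and $S_x,T_x$ are subsets of $A$, such that:
\begin{enumerate}
\item[(W1)] If $S_x\ne\emptyset$ then $p_x=0$. If $T_x\ne\emptyset$ then $q_x=1$.
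\item[(W2)] If $a\in S_x$ and $b\in T_x$ then $a=b$.
\end{enumerate}
Informally, $p_x$ and $q_x$ are the best approximations of $x$ in $K$ from below and from above, $S_x$ lists those $a$ for which $x\le u_a$, and $T_x$ lists those $a$ for which $u_a\le x$. Accordingly, we set
$$x\le y\iff p_x\le p_y,\quad q_x\le q_y,\quad S_x\supseteq S_y,\quad T_x\subs T_y.$$
Every nonempty set $X\subs W$ has a meet and a join in $W$, namely
$$\Bigl\langle\bigwedge p_x,\ \bigwedge q_x,\ \bigcup S_x,\ \bigcap T_x\Bigr\rangle
\qquad\text{and}\qquad
\Bigl\langle\bigvee p_x,\ \bigvee q_x,\ \bigcap S_x,\ \bigcup T_x\Bigr\rangle,$$
where $x$ ranges over $X$. Let us check that the first quadruple is in $W$; the second case is dual. If $\bigcup S_x\ne\emptyset$ then some $p_x$ is $0$. If $\bigcap T_x\ne\emptyset$ then every $q_x$ is $1$. If $a\in\bigcup S_x$ and $b\in\bigcap T_x$ then $a\in S_x$ and $b\in T_x$ for a single $x$, so $a=b$.

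We call $x\in W$
\begin{itemize}
\item \emph{low}, if $q_x=0$, or $q_x\le a$ for some $a\in S_x$, or $S_x$ is infinite;
\item \emph{high}, if $p_x=1$, or $p_x\ge a$ for some $a\in T_x$, or $T_x$ is infinite.
\end{itemize}
Everything below a low element is low and everything above a high element is high. Define $K[A]$ to be the poset of all elements of $W$ that are neither low nor high, with a least element $0$ and a greatest element $1$ adjoined.

We identify the bounds of $K$ with those of $K[A]$, and a proper element $c\in K$ with $\tup{c,c,\emptyset,\emptyset}$. For $a\in A$ we put
$$u_a=\tup{0,1,\{a\},\{a\}}.$$
This quadruple is neither low nor high, because $0<a<1$. Note that $u_a$ is incomparable with every proper element of $K$. Note also that the construction is self-dual: reversing the order interchanges $p$ with $q$, $S$ with $T$, and ``low'' with ``high''.

\begin{lemma}\label{LmStep}
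$K[A]$ is a complete lattice and $K\subs K[A]$ is an admissible extension. Furthermore, $|K[A]|\le|K|+\aleph_0$, and if $K$ is $\kappa$-Noetherian then so is $K[A]$.
\end{lemma}

\begin{proof}
Let $X$ be a nonempty set of proper elements of $K[A]$ and let $m$ be its meet in $W$. Then $m$ is not high. If $m$ is not low, it is the meet of $X$ in $K[A]$. If $m$ is low, then so are all lower bounds of $X$ in $W$, and the meet of $X$ in $K[A]$ is $0$. Joins are described dually. Hence $K[A]$ is a complete lattice.

If $X$ is a nonempty set of proper elements of $K$ whose meet in $K$ is $c$, then $m=\tup{c,c,\emptyset,\emptyset}$, which is low exactly when $c=0$. In either case, $c$ is the meet of $X$ in $K[A]$. Together with the dual statement, this shows that $K$ is a complete sublattice of $K[A]$.

Let $x\in K[A]$ and $c\in K$ be proper. If $q_x\le c$ then $T_x=\emptyset$ by (W1), and therefore $x\le c$. The converse is trivial. As $q_x\ne0$, it follows that the projection is given by $r(x)=q_x$. A nonzero meet of two proper elements is computed in $W$, so (M) holds for proper $x,y$. It is trivial when $x=1$ or $y=1$.

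The last statement follows from the fact that $S_x$ and $T_x$ are finite for every proper $x\in K[A]$.
\end{proof}

\begin{lemma}\label{LmPairs}
Assume $K$ has no comparable complements. Then the complementary pairs of $K[A]$ are exactly those of $K$ and the pairs $\{a,u_a\}$ with $a\in A$. In particular, $K[A]$ has no comparable complements.
\end{lemma}

\begin{proof}
By the description of meets and joins given above, proper elements $x,y\in K[A]$ are complementary if and only if the following two conditions hold:
\begin{enumerate}
\item[(i)] $q_x\wedge q_y=0$, or $q_x\wedge q_y\le a$ for some $a\in S_x\cup S_y$.
\item[(ii)] $p_x\vee p_y=1$, or $p_x\vee p_y\ge b$ for some $b\in T_x\cup T_y$.
\end{enumerate}
In particular, $\{a,u_a\}$ is a complementary pair for every $a\in A$. Now fix proper elements $x,y$ satisfying (i) and (ii).

Suppose first that $S_x,S_y,T_x,T_y$ are all empty. Then $q_x\wedge q_y=0$ and $p_x\vee p_y=1$. Hence $p_x\le q_x$ are both complements of $q_y$ in $K$, which gives $p_x=q_x$, that is, $x\in K$. Symmetrically, $y\in K$.

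Suppose now that one of the four sets is nonempty. By symmetry and duality, we may assume that $S_x\ne\emptyset$. Then $p_x=0$ by (W1). Since $y$ is not high, $p_y\ne1$, so (ii) provides $b\in T_x\cup T_y$ with $b\le p_y$. Using again that $y$ is not high, we see that $b\notin T_y$. Thus $b\in T_x$. Now (W2) gives $S_x=T_x=\{b\}$ and (W1) gives $q_x=1$. In other words, $x=u_b$.

As $p_y\ge b>0$, we have $S_y=\emptyset$ by (W1). Moreover, $q_x\wedge q_y=q_y\ne0$, so (i) says that $q_y\le b$. Hence $p_y=q_y=b$. Finally, $b\ne1$ implies $T_y=\emptyset$, and therefore $y=b$.

For the last statement, recall that $u_a$ is incomparable with every proper element of $K$.
\end{proof}

\subsection{The existence}

We can now put the pieces together. It costs nothing to prescribe any finite number of complements. The case of main interest is $n=1$, where the assumption on comparable complements is automatic.

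\begin{theorem}[Existence]\label{ThmMain}
Let $n\ge1$ be an integer. Let $B$ be a $\kappa$-Noetherian complete lattice with no comparable complements, in which every element has at most $n$ complements. Let $\lambda\ge|B|$ be a cardinal satisfying $\lambda^{<\kappa}=\lambda$. Then $B$ is a complete sublattice of a $\kappa$-Noetherian complete lattice $L$ such that $|L|\le\lambda$ and every proper element of $L$ has exactly $n$ complements.
\end{theorem}

\begin{proof}
Note that $\lambda\ge2^{<\kappa}\ge\kappa$. We define a semi-continuous sequence $\{L_\alpha\}_{\alpha<\kappa}$, starting with $L_0=B$. Given $L_\alpha$, let $A_\alpha$ be the set of its proper elements that have fewer than $n$ complements in $L_\alpha$, and put
$$L_{\alpha+1}=L_\alpha[A_\alpha].$$
For a limit ordinal $\delta<\kappa$, let $L_\delta$ be the limit of $\{L_\alpha\}_{\alpha<\delta}$. We check by induction on $\beta<\kappa$ that:
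\begin{enumerate}
\item[(a)] $L_\alpha\subs L_\beta$ is admissible for every $\alpha\le\beta$.
\item[(b)] $L_\beta$ has no comparable complements, and each of its elements has at most $n$ complements.
\item[(c)] $L_\beta$ is $\kappa$-Noetherian and $|L_\beta|\le\lambda$.
\end{enumerate}
At a successor step, (a) and (c) follow from Lemma~\ref{LmStep}, while (b) follows from Lemma~\ref{LmPairs} and the choice of $A_\alpha$.

Let $\beta$ be a limit ordinal. Then (a) is Lemma~\ref{LmNoNew}(a). A failure of (b) would be witnessed by finitely many complementary pairs. By Lemma~\ref{LmNoNew}(b), all of them would lie in a single $L_\alpha$ with $\alpha<\beta$, contrary to the inductive hypothesis. Condition (c) holds because $L_\beta$ is a subposet of a product of fewer than $\kappa$ lattices satisfying (c), and $\lambda^{<\kappa}=\lambda$.

Let $L=\bigcup_{\alpha<\kappa}L_\alpha$. By Theorem~\ref{ThmComplete}, $L$ is complete and $\kappa$-Noetherian, and $B$ is a complete sublattice of $L$. Clearly, $|L|\le\lambda$. By (b), no element of $L$ has more than $n$ complements. Finally, a proper element of $L_\alpha$ receives a new complement at each successor step as long as it has fewer than $n$ of them, so it has $n$ complements in $L_{\alpha+n}$.
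\end{proof}

\section{Applications}\label{SecApp}

We now specialize Theorem~\ref{ThmMain} to $n=1$. Since $0$ and $1$ always have exactly one complement, the resulting lattices are uniquely complemented.

\subsection{Embedding theorems}

The next two statements together give Theorem~A.

\begin{corollary}
A complete lattice $B$ is a complete sublattice of a complete uniquely complemented lattice if and only if every element of $B$ has at most one complement.
\end{corollary}

\begin{proof}
The condition is obviously necessary. For the converse, let $\mu=|B|+\aleph_0$ and apply Theorem~\ref{ThmMain} with $\kappa=\mu^+$ and $\lambda=2^\mu$.
\end{proof}

\begin{corollary}\label{CorDil}
Let $\mu$ be an infinite cardinal. Every lattice $K$ of cardinality $\le\mu$ embeds into a complete uniquely complemented lattice of cardinality $\le2^\mu$, in such a way that all existing joins and meets of nonempty subsets of $K$ are preserved.
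\end{corollary}

\begin{proof}
Let $B$ be the MacNeille completion of $K$, with a new least element and a new greatest element adjoined. The embedding of $K$ into $B$ preserves all existing joins and meets of nonempty sets. The meet of two proper elements of $B$ is proper, so no proper element has a complement. The MacNeille completion is a subposet of the power set of $K$, hence $B$ is $\mu^+$-Noetherian and $|B|\le2^\mu$. Apply Theorem~\ref{ThmMain} with $\kappa=\mu^+$ and $\lambda=2^\mu$.
\end{proof}

If infinite operations need not be preserved, one can keep the bounds, and thereby the complements.

\begin{corollary}
Let $K$ be a bounded lattice in which every element has at most one complement. Then $K$ embeds into a complete uniquely complemented lattice, with $0$ and $1$ preserved. In particular, every uniquely complemented lattice has a complement-preserving embedding into a complete one.
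\end{corollary}

\begin{proof}
Let $B$ be the complete lattice of all nonempty ideals of $K$. It contains $K$, with the same bounds, as the set of principal ideals. Assume that $I,J\in B$ are complementary. Then $I\cap J=\{0\}$ and $i\vee j=1$ for some $i\in I$, $j\in J$. Given $x\in I$, both $i$ and $i\vee x$ are complements of $j$, so $x\le i$. Thus $I$ is generated by $i$ and, symmetrically, $J$ is generated by $j$. It follows that all complementary pairs of $B$ lie in $K$, so Theorem~\ref{ThmMain} applies to $B$.
\end{proof}

\subsection{Small examples}

A lattice is \emph{weakly atomic} if every interval $[a,b]$ with $a<b$ contains elements $c<d$ such that nothing lies strictly between $c$ and $d$. For the lower bound below we use the theorem of Bandelt \& Padmanabhan~\cite{BP}: \emph{every weakly atomic uniquely complemented lattice is distributive}.

\begin{theorem}
For every infinite cardinal $\lambda$ with $\lambda^{\aleph_0}=\lambda$ there is a non-modular complete uniquely complemented lattice of cardinality $\lambda$ in which all well ordered chains are countable. The least cardinality of a non-distributive complete uniquely complemented lattice is $2^{\aleph_0}$.
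\end{theorem}

\begin{proof}
Take the five-element non-modular lattice and add $\lambda$ elements, each comparable only with its two bounds. Then adjoin new bounds. The resulting lattice $B$ has finite height, so it is complete and $\aleph_1$-Noetherian. As in Corollary~\ref{CorDil}, no proper element of $B$ has a complement. Theorem~\ref{ThmMain} with $\kappa=\aleph_1$ gives the first statement, which applies in particular to $\lambda=2^{\aleph_0}$.

Now let $L$ be any non-distributive complete uniquely complemented lattice. It is not weakly atomic, so it has a non-trivial interval whose order is dense. Hence $L$ contains a chain $\{c_t\}_{t\in\mathbb Q}$ ordered like the rationals. The elements $\bigvee_{t<s}c_t$, where $s\in\mathbb R$, are pairwise distinct, so $|L|\ge2^{\aleph_0}$.
\end{proof}

\section{Orthomodular lattices: failure of completion}\label{SecOML}

We finish by showing that the results above have no analogue for orthomodular lattices.

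An \emph{ortholattice} is a bounded lattice with an order-reversing involution $x\mapsto x^\perp$ such that $x^\perp$ is a complement of $x$. We write $x\perp y$ for $x\le y^\perp$. This relation is symmetric, and $x\perp x$ only for $x=0$. An ortholattice is \emph{orthomodular} if
$$x\le y\implies y=x\vee(y\wedge x^\perp).$$
Every modular ortholattice is orthomodular. Embeddings are required to preserve only the operations $\vee$, $\wedge$ and ${}^\perp$. A lattice is \emph{$\sigma$-complete} if its countable subsets have joins and meets.

\subsection{Sasaki projections}

Fix an orthomodular lattice $L$ and $a\in L$. The \emph{Sasaki projection} $\phi_a\colon L\to[0,a]$ is defined by
$$\phi_a(x)=a\wedge(x\vee a^\perp).$$
The orthomodular law, in its dual form, says that $\phi_a(x\vee a^\perp)=\phi_a(x)=x$ for $x\le a$. So the map $x\mapsto x\vee a^\perp$ and $\phi_a$ form an embedding-projection pair from $[0,a]$ to $L$. The following lemma is classical (see~\cite{Fou, Kal}); we recall the short proof.

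\begin{lemma}\label{LmSasaki}
For $x,y\in L$ we have $\phi_a(x)\perp y$ if and only if $x\perp\phi_a(y)$. Consequently, $\phi_a$ preserves all existing joins.
\end{lemma}

\begin{proof}
By orthomodularity, $x\vee a^\perp=a^\perp\vee\phi_a(x)$. Thus, if $\phi_a(x)\le y^\perp$ then
$$x\le a^\perp\vee(a\wedge y^\perp)=\phi_a(y)^\perp.$$
The converse follows by symmetry. If $s=\bigvee X$ then $\phi_a(s)\perp y$ iff $x\perp\phi_a(y)$ for all $x\in X$, iff $\phi_a(x)\perp y$ for all $x\in X$. As $y$ is arbitrary, $\phi_a(s)=\bigvee_{x\in X}\phi_a(x)$.
\end{proof}

If $T$ is a one-to-one bounded self-adjoint operator on a Hilbert space, then every vector $v$ lies in the closed linear span of $Tv,T^2v,\dots$. It turns out that a version of this fact follows from orthomodularity and $\sigma$-completeness alone.

\begin{lemma}\label{LmCyclic}
Let $L$ be a $\sigma$-complete orthomodular lattice and let $a,b,c\in L$ satisfy $a\wedge b^\perp=0$ and $c\le a$. Put $\tau=\phi_a\circ\phi_b$. Then
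$$c\le\bigvee_{k\ge1}\tau^k(c).$$
\end{lemma}

\begin{proof}
Let $t=\bigvee_{k\ge1}\tau^k(c)$ and $s=c\vee t$. Then $t\le s\le a$ and, by Lemma~\ref{LmSasaki}, $\tau(s)=t$. Put $z=s\wedge t^\perp$. Since $\tau(z)\le\tau(s)=t$, we have $\phi_a(\phi_b(z))\perp z$. By Lemma~\ref{LmSasaki}, $\phi_b(z)\perp\phi_a(z)=z$. As $\phi_b$ is idempotent, this can be written as $\phi_b(\phi_b(z))\perp z$, and the same lemma gives $\phi_b(z)\perp\phi_b(z)$. Hence $\phi_b(z)=0$. In other words, $\phi_b(z)\perp1$, and therefore $z\perp\phi_b(1)=b$. We conclude that $z\le a\wedge b^\perp=0$. By orthomodularity, $s=t\vee z=t$, so $c\le t$.
\end{proof}

\subsection{The example}

It remains to observe that no fixed finite part of the join in Lemma~\ref{LmCyclic} suffices in all finite dimensions.

\begin{proof}[Proof of Theorem B]
For $N\ge1$, let $K_N$ be the modular ortholattice of all linear subspaces of the Euclidean space with orthonormal basis $e_1,\dots,e_N,f_1,\dots,f_N$. In $K_N$, the element $\phi_a(x)$ is the image of the subspace $x$ under the orthogonal projection onto $a$. Put $t_i=1/(i+1)$ and
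$$g_i=\sqrt{t_i}\,e_i+\sqrt{1-t_i}\,f_i,\qquad v_k=\sum_{i=1}^N t_i^k e_i.$$
Define
\begin{align*}
a_N&=\operatorname{span}\{e_1,\dots,e_N\}, & b_N&=\operatorname{span}\{g_1,\dots,g_N\},\\
c_N&=\operatorname{span}\{v_0\}, & d_N&=\operatorname{span}\{v_k\colon 1\le k<N\}.
\end{align*}
The vectors $g_i$ are orthonormal. Projecting $e_i$ onto $b_N$ and then onto $a_N$ gives $t_ie_i$. Hence $a_N\wedge b_N^\perp=0$, and $(\phi_{a_N}\circ\phi_{b_N})^k(c_N)$ is spanned by $v_k$, so it is contained in $d_N$ for $1\le k<N$. The numbers $t_i$ are distinct, so by the Vandermonde determinant the vectors $v_0,\dots,v_{N-1}$ are linearly independent. Thus $c_N\not\le d_N$.

Consider the quotient of $\prod_{N\ge1}K_N$ obtained by identifying sequences that agree for all but finitely many $N$. It is a modular ortholattice, since this class is defined by equations. Let $a,b,c,d$ be the classes of the four sequences defined above, and let $K$ be the sub-ortholattice they generate. With $\tau=\phi_a\circ\phi_b$, the following relations hold in $K$:
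$$a\wedge b^\perp=0,\qquad c\le a,\qquad \tau^k(c)\le d\ \text{ for every }k\ge1,\qquad c\not\le d.$$
Each $\tau^k(c)$ is given by an ortholattice term in $a,b,c$, so these relations persist in every ortholattice into which $K$ embeds. If such an ortholattice were orthomodular and $\sigma$-complete, Lemma~\ref{LmCyclic} would give $c\le\bigvee_{k\ge1}\tau^k(c)\le d$, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} M.~E. Adams, J. Sichler, \emph{Lattices with unique complementation}, Pacific J. Math. 92 (1981) 1--13.

\bibitem{BP} H.-J. Bandelt, R. Padmanabhan, \emph{A note on lattices with unique comparable complements}, Abh. Math. Sem. Univ. Hamburg 48 (1979) 112--113.

\bibitem{BW} G. Birkhoff, M. Ward, \emph{A characterization of Boolean algebras}, Ann. of Math. 40 (1939) 609--610.

\bibitem{BH} G. Bruns, J. Harding, \emph{Algebraic aspects of orthomodular lattices}, in: Current Research in Operational Quantum Logic, Kluwer, 2000, 37--65.

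\bibitem{CG} C.~C. Chen, G. Gr\"atzer, \emph{On the construction of complemented lattices}, J. Algebra 11 (1969) 56--63.

\bibitem{Dil} R.~P. Dilworth, \emph{Lattices with unique complements}, Trans. Amer. Math. Soc. 57 (1945) 123--154.

\bibitem{Fou} D.~J. Foulis, \emph{Baer $*$-semigroups}, Proc. Amer. Math. Soc. 11 (1960) 648--654.

\bibitem{Gra} G. Gr\"atzer, \emph{Two problems that shaped a century of lattice theory}, Notices Amer. Math. Soc. 54 (2007) 696--707.

\bibitem{LTF} G. Gr\"atzer, \emph{Lattice Theory: Foundation}, Birkh\"auser, 2011.

\bibitem{Har91} J. Harding, \emph{Orthomodular lattices whose MacNeille completions are not orthomodular}, Order 8 (1991) 93--103.

\bibitem{Har94} J. Harding, \emph{The MacNeille completion of a uniquely complemented lattice}, Canad. Math. Bull. 37 (1994) 222--227.

\bibitem{Har98} J. Harding, \emph{Canonical completions of lattices and ortholattices}, Tatra Mt. Math. Publ. 15 (1998) 85--96.

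\bibitem{Har08} J. Harding, \emph{$\kappa$-complete uniquely complemented lattices}, Order 25 (2008) 121--129.

\bibitem{HarS} J. Harding, \emph{Completions of ordered algebraic structures: a survey}, in: Interval/Probabilistic Uncertainty and Non-classical Logics, Springer, 2008, 231--244.

\bibitem{Hun} E.~V. Huntington, \emph{Sets of independent postulates for the algebra of logic}, Trans. Amer. Math. Soc. 5 (1904) 288--309.

\bibitem{Kal} G. Kalmbach, \emph{Orthomodular Lattices}, Academic Press, 1983.

\bibitem{Kap} I. Kaplansky, \emph{Any orthocomplemented complete modular lattice is a continuous geometry}, Ann. of Math. 61 (1955) 524--541.

\bibitem{Kub} W. Kubi\'s, \emph{Fra\"iss\'e sequences: category-theoretic approach to universal homogeneous structures}, Ann. Pure Appl. Logic 165 (2014) 1755--1811.

\bibitem{Sal} V.~N. Sali\u\i, \emph{Lattices with Unique Complements}, Transl. Math. Monographs 69, Amer. Math. Soc., 1988.

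\bibitem{Shch} E.~V. \v S\v cepin, \emph{Topology of limit spaces of uncountable inverse spectra}, Russian Math. Surveys 31 (1976), no.~5, 155--191.

\bibitem{Sco} D. Scott, \emph{Continuous lattices}, in: Toposes, Algebraic Geometry and Logic, Lecture Notes in Math. 274, Springer, 1972, 97--136.

\bibitem{ST} R.~M. Solovay, S. Tennenbaum, \emph{Iterated Cohen extensions and Souslin's problem}, Ann. of Math. 94 (1971) 201--245.

\end{thebibliography}

\end{document}
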